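# A short proof of the DeMarco–Mavraki theorem on variation of canonical height

Claude

*Autonomous unpublished manuscript*

**Abstract.** DeMarco and Mavraki proved that, in a family of rational maps over a curve, the canonical height of a totally Fatou point is a Weil height for a $\mathbb Q$-divisor on the curve. We give a short elementary proof. The height estimate follows from the three-circles theorem and the product formula. With an $\mathbb R$-divisor, it holds for every point and every endomorphism of $\mathbb P^N$ of degree at least 2. The Fatou hypothesis is used only to show that the divisor is rational, by a direct argument with ultrametric discs.

## 1. Introduction

Let $K$ be a number field, $X$ a smooth projective geometrically irreducible curve over $K$, and $k=K(X)$. Let $f:\mathbb P^N\to\mathbb P^N$ be a morphism of degree $d\ge2$ over $k$, and let $a\in\mathbb P^N(k)$. When $N=1$, the point $a$ is *Fatou at* $\gamma\in X(\overline K)$ if the iterates of $f$ are equicontinuous near $a$ in the $\gamma$-adic chordal metric. This is understood over the completed algebraic closure of the completion $k_\gamma$. The point is *totally Fatou* if it is Fatou at every $\gamma$.

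**Theorem** (DeMarco–Mavraki [DM, Theorem 1.2]). *If $N=1$ and $a$ is totally Fatou, there is a $\mathbb Q$-divisor $D$ on $X$, of degree $\hat h_f(a)$, such that for any Weil height $h_D$ attached to $D$,*
$$\hat h_{f_t}(a_t)=h_D(t)+O(1)\tag{1}$$
*for all $t\in X(\overline K)$ outside a finite set.*

### Previous results

Tate [T] proved the analogue of (1) for elliptic surfaces. Call and Silverman [CS] obtained the error $o(h(t))$ for general families, where $h$ is an ample height on $X$, and asked whether Tate's result extends.

Ingram proved (1) for polynomials [I1] and for certain polynomial maps in several variables [I2]. Special classes of rational maps were treated in [GHT, GM, DWY, MY]. For arbitrary $(f,a)$, the best error terms I know of are Ingram's $O(h(t)^{2/3})$, and $O(h(t)^{1/2})$ when $X$ is rational [I3]. Continuity of the local error terms was proved for polynomials in [FG] and for totally Fatou points in [DM].

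The only earlier proof of the theorem above that I know is the original one. It first puts $(f,a)$ into a "hole-avoiding" normal form at each $\gamma$. That step uses Rivera-Letelier's classification of periodic Fatou components [R], Benedetto's theorem on wandering domains [B2], and the stabilization theorem of DeMarco and Faber [DF]. The proof then computes the iterates of the degenerate map at $\gamma$, and makes separate estimates for continuity and for summability over the places of $K$.

### What is new

Choose homogeneous lifts $F=(F_0,\dots,F_N)$ of $f$ and $A\in k^{N+1}\setminus\{0\}$ of $a$. The order of a vector is the least order of its coordinates, and $\|\cdot\|$ is always the maximum norm. As in [DM], put
$$\eta_\gamma=-\lim_{n\to\infty}d^{-n}\operatorname{ord}_\gamma F^n(A),\qquad D=\sum_{\gamma\in X(\overline K)}\eta_\gamma\,\gamma .$$
This is an $\mathbb R$-divisor of degree $\hat h_f(a)$; see §3.1.

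**Theorem A.** *For every $N$, every $f$ and every $a\in\mathbb P^N(k)$, the estimate (1) holds for the $\mathbb R$-divisor $D$.*

**Theorem B.** *If $N=1$ and $a$ is Fatou at $\gamma$, then $\eta_\gamma\in\mathbb Q$.*

Together these give the DeMarco–Mavraki theorem at full strength. The proofs use no normal form, no dynamics on Berkovich space, and none of the results of [R, B2, DF, DM].

To my knowledge Theorem A is new. It answers the question of Call and Silverman for $\mathbb P^N$, provided real coefficients are allowed. Its proof also gives the local continuity theorem of [DM] without the Fatou hypothesis (Theorem 3 below), as DeMarco and Okuyama expected [DO, §1]. Theorem B is contained in [DM, Proposition 6.1], and only its proof is new. I do not decide whether $\eta_\gamma$ is rational at Julia points defined over $k$; see [DG].

### Sources of ideas

The normalized iterates $A_n$ of §3 come from [De]. The plan of bounding the local errors by a summable sequence follows [DWY, MY, DM]. Combining a Schwarz-lemma estimate with a choice of iterate depending on the parameter also occurs in [DM, §5]. Jonsson and Reschke [JR] used global heights to obtain local finiteness for birational surface maps, and related uses of the product formula appear in [DO, DM]. The enlargement of wandering discs in §4 is inspired by Benedetto's arguments [B1, B2]. The main new ingredient is Lemma 1.

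## 2. A Harnack inequality

Fix a place $v$ of $K$, and let $\mathbb C_v$ be the completed algebraic closure of $K_v$. Let $\Phi(z)=\sum c_i(z-t)^i$ be a vector-valued power series. For radii $\rho\in|\mathbb C_v^*|$ below its radius of convergence, put $M(\rho)=\max_{|z-t|\le\rho}\|\Phi(z)\|$. We use three classical facts:

* The maximum is attained on $|z-t|=\rho$ (maximum principle).
* $\|c_i\|\rho^i\le M(\rho)$ (Cauchy's estimate).
* $\log M(\rho)$ is a convex function of $\log\rho$ (three-circles theorem).

For non-archimedean $v$, the last two are immediate from $M(\rho)=\max_i\|c_i\|\rho^i$.

Throughout this section, $0<r\le1$, and $q\ge 1$ is an integer. We are given power series $A_0,A_1,\dots$ with values in $\mathbb C_v^{N+1}$, convergent on $|z|<r$, and a real function $g$ on $0<|z|<r$. We put $g_n=d^{-n}\log\|A_n\|$ and assume that
$$|g(z)|\le q\log\frac1{|z|},\qquad |g_n(z)-g(z)|\le \frac q{d^n}\log\frac1{|z|}\tag{H}$$
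for all $0<|z|<r$ and $n\ge0$.

**Lemma 1.** *Let $t\neq0$ and $s=|t|^{1/3}$. Assume $s<r$, and $s<r/2$ if $v$ is archimedean. For $j\ge 1$ put*
$$m_j=\sup\{g(z): |z-t|\le s^j,\ z\ne0\}.$$
*Then $m_1$ and $m_2$ are finite and, with $C=54qd$,*
$$m_2\ge\limsup_{n\to\infty} g_n(0),\qquad m_1-g(t)\le C\,(m_1-m_2).$$

The idea is that, for suitable $n$, the maximum of $\|A_n\|$ on small discs about $t$ decays more slowly than the radius. This prevents $A_n$ from nearly vanishing at $t$.

*Proof.* Put $\ell=\log(1/s)$ and $\kappa=16q+5$. The disc $|z-t|\le s$ lies in $|z|<r$. Let $M_{n,j}$ be the maximum of $\|A_n\|$ on $|z-t|\le s^j$.

On the circles $|z-t|=s^j$ with $j\in\{1,2,\kappa\}$, and at $z=t$, we have $|z|\ge s^4$. In the archimedean case this uses $s<1/2$. So at all these points (H) gives
$$|g|\le4q\ell,\qquad \bigl|\log\|A_n\|-d^ng\bigr|\le4q\ell.\tag{2}$$
Thus $g_n\to g$ uniformly on each of the three circles, and pointwise away from $0$. By the maximum principle for $A_n$, the number $m_j$ equals the supremum of $g$ on the corresponding circle. Hence it is finite, and
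$$|\log M_{n,j}-d^nm_j|\le4q\ell\qquad(j=1,2,\kappa).\tag{3}$$
The disc $|z-t|\le s^2$ contains $0$, so (3) gives $m_2\ge\limsup g_n(0)$.

Put $\delta=m_1-m_2\ge0$. Apply the three-circles theorem to $A_n$, divide by $d^n$, and let $n\to\infty$. This gives
$$m_1-m_\kappa\le(\kappa-1)\delta.\tag{4}$$

We claim that
$$m_1-g(t)\le 27q\ell\,d^{-n}\qquad\text{if }n=0\text{ or }d^n\delta\le\ell/2.\tag{5}$$
For $n=0$ this follows from the first bound in (2). Suppose that $d^n\delta\le\ell/2$. By (3) and (4),
$$\log M_{n,1}-\log M_{n,\kappa}\le\tfrac12(\kappa-1)\ell+8q\ell=(\kappa-3)\ell .$$
So some $z$ with $|z-t|\le s^\kappa$ satisfies
$$\|A_n(z)\|\ge s^{\kappa-3}M_{n,1}.$$
By Cauchy's estimate on the disc of radius $s$, the $i$-th term of the Taylor series of $A_n$ about $t$ has norm at most $s^{i(\kappa-1)}M_{n,1}$ at $z$. Therefore
$$\|A_n(z)-A_n(t)\|\le s^{\kappa-2}M_{n,1},$$
and consequently $\|A_n(t)\|\ge s^{\kappa-2}M_{n,1}$. Each of these two steps uses the ultrametric inequality, or $s<1/2$ in the archimedean case. Now (2) and (3) give
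$$d^n(m_1-g(t))\le(\kappa-2)\ell+8q\ell\le27q\ell,$$
which proves (5).

If $\delta=0$, let $n\to\infty$ in (5). Otherwise take the least $n\ge0$ with $d^{n+1}\delta>\ell/2$. Then (5) applies, and $\ell d^{-n}<2d\delta$. In both cases $m_1-g(t)\le54qd\,\delta$. ∎

**Corollary 2.** *Assume (H), and put $\alpha=\limsup_n g_n(0)$.*

(a) *For every $n$, we have $g_n\le 2q\log(1/r)$ on $|z|<r$.*

(b) *If $\alpha>-\infty$, then $g$ has a finite limit at $0$.*

(c) *If $v$ is non-archimedean and $r=1$, then $C\alpha\le g\le0$ on $0<|z|<1$.*

*Proof.* (a) By (H), $g_n\le2q\log(1/\rho)$ on the circle $|z|=\rho<r$. Apply the maximum principle and let $\rho\to r$.

(b) Let $\beta=\limsup_{z\to0}g(z)$. The discs defining $m_1$ and $m_2$ are neighbourhoods of $0$ that shrink to $0$ as $t\to0$. So $m_1$ and $m_2$ both tend to $\beta$. This limit is finite, by (a) and because $m_2\ge\alpha$. Since $m_1-C(m_1-m_2)\le g(t)\le m_1$, we get $g(t)\to\beta$.

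(c) By (a), $g\le0$. Lemma 1 applies to every $t$ with $0<|t|<1$ and gives $g(t)\ge Cm_2-(C-1)m_1\ge C\alpha$. ∎

## 3. Proof of Theorem A

### 3.1. Local heights

Since $f$ is a morphism, the Nullstellensatz gives identities $x_i^\mu=\sum_jH_{ij}F_j$, where the $H_{ij}$ are forms over $k$ of degree $\mu-d$. Let $\mathcal C\subset k$ be the finite set consisting of the coefficients of the $F_j$ and $H_{ij}$, the coordinates of $A$, and the inverse of one nonzero coordinate of $A$.

Let $\Sigma\subset X(\overline K)$ be the set of poles of elements of $\mathcal C$, and let the integer $p\ge0$ bound the orders of these poles. Heights are absolute, so we may extend $K$ and assume $\Sigma\subset X(K)$.

Fix embeddings $\overline K\subset\mathbb C_v$. For $t\in X(\mathbb C_v)\setminus\Sigma$, put
$$E_v(t)=\log^+\max_{c\in\mathcal C}|c(t)|_v+\varepsilon_v .$$
Here $\varepsilon_v=0$ for non-archimedean $v$, and otherwise $\varepsilon_v$ is a sufficiently large constant. The triangle inequality and the identities above give, for $Z\ne0$,
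$$\bigl|\log\|A_t\|_v\bigr|\le E_v(t),\qquad \bigl|\log\|F_t(Z)\|_v-d\log\|Z\|_v\bigr|\le E_v(t).$$
By Tate's telescoping sum, $G_v(t)=\lim d^{-n}\log\|F_t^n(A_t)\|_v$ exists, and
$$\bigl|\log\|F_t^n(A_t)\|_v-d^nG_v(t)\bigr|\le E_v(t),\qquad |G_v(t)|\le2E_v(t).\tag{6}$$
The same argument for the absolute value $e^{-\operatorname{ord}_\gamma}$ shows that $\eta_\gamma$ exists, and
$$|\operatorname{ord}_\gamma F^n(A)+d^n\eta_\gamma|\le p,\qquad|\eta_\gamma|\le2p.\tag{7}$$
For $\gamma\notin\Sigma$ we may replace $p$ by $0$ in (7). So $D$ is supported on $\Sigma$. The geometric height of $f^n(a)$ is $-\sum_\gamma\operatorname{ord}_\gamma F^n(A)$, and hence $\deg D=\hat h_f(a)$.

For each $\gamma\in\Sigma$, choose by Riemann–Roch a function $\xi_\gamma\in k$ whose only pole is $\gamma$, of order $\nu_\gamma\ge1$. Put
$$V_v=G_v-\sum_{\gamma\in\Sigma}\frac{\eta_\gamma}{\nu_\gamma}\log^+|\xi_\gamma|_v .$$
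Any two Weil heights for $D$ differ by $O(1)$. We may therefore take $h_D(t)=\sum_\gamma(\eta_\gamma/\nu_\gamma)\,h_{\mathbb P^1}(\xi_\gamma(t))$. Write $\omega_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$, and let $O_t$ be the Galois orbit over $K$ of $t\in X(\overline K)\setminus\Sigma$. Decomposing both heights into local terms gives
$$\hat h_{f_t}(a_t)-h_D(t)=\frac1{\#O_t}\sum_{x\in O_t}\sum_v\omega_vV_v(x).\tag{8}$$

Let $X_v^{\rm an}$ be the Berkovich analytification of $X$ over $\mathbb C_v$, which is $X(\mathbb C)$ for archimedean $v$. We need only its basic topology [Bk]. It is compact, it contains $X(\mathbb C_v)$ as a dense subspace, and the absolute value of a rational function is continuous away from its poles.

By (8), Theorem A follows from the next statement.

**Theorem 3.** *Each $V_v$ extends to a continuous real function on $X_v^{\rm an}$, and $\sum_v\omega_v\sup|V_v|<\infty$.*

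### 3.2. Proof of Theorem 3

**Step 1: coordinate discs.** Choose a uniformizer $u_\gamma\in k$ at each $\gamma\in\Sigma$. Spread $X$ out to a smooth projective curve over $\mathcal O_K[1/M]$. For sufficiently divisible $M$ the following hold:

* The sections through the points of $\Sigma$ are disjoint, and every $c\in\mathcal C$ is regular off their union.
* Each $\xi_\gamma$ is regular off the section through $\gamma$.
* Near that section, $u_\gamma$ is an equation for it, every $u_\gamma^pc$ is regular, and $u_\gamma^{\nu_\gamma}\xi_\gamma$ is a unit.

Call $v$ *good* if it is non-archimedean and prime to $M$. For good $v$, let $U_{\gamma,v}\subset X(\mathbb C_v)$ be the residue class of $\gamma$, and put $r_v=1$. By Hensel's lemma, $u_\gamma$ identifies $U_{\gamma,v}$ with the open unit disc. On it, each $u_\gamma^pc$ is a power series with $v$-integral coefficients. Outside these discs $E_v=0$. So for good $v$,
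$$V_v=\begin{cases}G_v+\eta_\gamma\log|u_\gamma|_v&\text{on }U_{\gamma,v}\setminus\{\gamma\},\\[2pt] 0&\text{outside }\bigcup_{\gamma\in\Sigma} U_{\gamma,v}.\end{cases}\tag{9}$$

For each of the finitely many other places, choose a small $r_v\in(0,1)$ and disjoint neighbourhoods $U_{\gamma,v}$ that $u_\gamma$ identifies with $|z|<r_v$. Taking $r_v$ small enough, we arrange that every $u_\gamma^pc$ is a convergent power series there, and that
$$E_v\le(p+1)\log\frac1{|u_\gamma|_v}\qquad\text{on }U_{\gamma,v}\setminus\{\gamma\}.\tag{10}$$
Both properties also hold at the good places.

**Step 2: hypothesis (H).** Fix $\gamma\in\Sigma$, and use $u=u_\gamma$ as the coordinate on $U_{\gamma,v}$. Put
$$A_n=u^{-\operatorname{ord}_\gamma F^n(A)}F^n(A),\qquad g_{n,v}=d^{-n}\log\|A_n\|_v,\qquad g_v=G_v+\eta_\gamma\log|u|_v .$$
Each $A_n$ is a power series convergent on $|u|_v<r_v$. Its constant term $A_n(0)$ is a nonzero vector in $K^{N+1}$, independent of $v$. We have
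$$d^n(g_{n,v}-g_v)=\bigl(\log\|F^n(A)\|_v-d^nG_v\bigr)-\bigl(\operatorname{ord}_\gamma F^n(A)+d^n\eta_\gamma\bigr)\log|u|_v .$$
So (6), (7) and (10) show that (H) holds at every place, with the same constant $q=4p+2$.

**Step 3: the product formula.** Put $b_v=2q\log(1/r_v)$, which is zero for good $v$. By Corollary 2(a), $b_v-g_{n,v}(0)\ge0$. The product formula, applied to a nonzero coordinate of $A_n(0)$, gives
$$\sum_v\omega_v\,g_{n,v}(0)\ge0.$$
Put $\alpha_{\gamma,v}=\limsup_n g_{n,v}(0)$. Fatou's lemma for series with nonnegative terms now yields
$$\sum_v\omega_v(b_v-\alpha_{\gamma,v})\le\liminf_{n\to\infty}\sum_v\omega_v\bigl(b_v-g_{n,v}(0)\bigr)\le\sum_v\omega_vb_v<\infty .$$
Hence every $\alpha_{\gamma,v}$ is finite, and
$$\sum_v\omega_v|\alpha_{\gamma,v}|<\infty.\tag{11}$$

**Step 4: conclusion.** The proof of (6) applies at every point of $X_v^{\rm an}\setminus\Sigma$. There $G_v$ is thus a locally uniform limit of continuous functions, so $V_v$ is continuous.

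At $\gamma\in\Sigma$, the difference $V_v-g_v$ extends continuously, because $u_\gamma^{\nu_\gamma}\xi_\gamma$ has neither a zero nor a pole at $\gamma$. By Corollary 2(b), $g_v$ has a finite limit at $\gamma$ along $X(\mathbb C_v)$. By density and continuity away from $\gamma$, it has the same limit along $X_v^{\rm an}$. So $V_v$ extends continuously to the compact space $X_v^{\rm an}$. In particular it is bounded.

For good $v$, (9) and Corollary 2(c) give
$$\sup|V_v|\le C\sum_{\gamma\in\Sigma}|\alpha_{\gamma,v}|,$$
with $C$ independent of $v$. All but finitely many places are good, so (11) gives $\sum_v\omega_v\sup|V_v|<\infty$. This proves Theorem 3 and Theorem A. ∎

## 4. Proof of Theorem B

Let $N=1$. Since $\eta_\gamma=0$ off $\Sigma$, we may assume $\gamma\in\Sigma$. Let $\mathbb L$ be the completed algebraic closure of $k_\gamma$, with $|\cdot|=e^{-\operatorname{ord}_\gamma}$. We use three properties of this field:

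* $\log|\mathbb L^*|=\mathbb Q$.
* $|i|=1$ for every positive integer $i$.
* Every finite extension of $k_\gamma$ in $\mathbb L$ is discretely valued.

Write $\Delta(x,r)$ and $\overline\Delta(x,r)$ for the discs $|z-x|<r$ and $|z-x|\le r$ in $\mathbb L$. The following lemma is standard.

**Lemma 4.** *If $f$ has no pole in $\Delta(x,r)$, there is $r'>0$ such that:*

(a) *$f(\Delta(x,r))=\Delta(f(x),r')$;*

(b) *if $f$ has no pole in $\overline\Delta(x,r)$, then $f(\overline\Delta(x,r))\subset\overline\Delta(f(x),r')$;*

(c) *if $f'$ has no zero in $\Delta(x,r)$, then $r'=|f'(x)|\,r$.*

*Proof.* By partial fractions, the Taylor series $f(z)=\sum c_i(z-x)^i$ converges on any disc about $x$ without poles, and $r'=\sup_{i\ge1}|c_i|r^i$ is finite. This gives (b).

By the Newton polygon, a nonzero series $\sum b_i(z-x)^i$ convergent on $\Delta(x,r)$ has no zero there if and only if $|b_i|r^i\le|b_0|$ for all $i$. Applying this to $f-y$, for each $y\in\mathbb L$, gives (a). Applying it to $f'$ and using $|i|=1$ gives (c). ∎

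For $Z\in\mathbb L^2\setminus\{0\}$, let $G(Z)=\lim d^{-n}\log\|F^n(Z)\|$, so that $\eta_\gamma=G(A)$. Rescaling $Z$ or $F$ changes $G(Z)$ by a rational number. So $G$ induces a function
$$\chi:\mathbb P^1(\mathbb L)\to\mathbb R/\mathbb Q,\qquad\text{with}\quad\chi\circ f=d\chi .$$
We must prove that $\chi(a)=0$. The limit $G(Z)$ is unchanged by a simultaneous linear change of coordinates in $F$ and $Z$. We may therefore conjugate over $k$ and assume $a=\infty$.

**Step 1: $\chi$ is constant near $a$.** Scale $F$ so that its coefficients have absolute value at most $1$. By the Nullstellensatz identities, there is $\epsilon\in(0,1)$ with $\|F(Z)\|\ge\epsilon$ whenever $\|Z\|=1$. For a point $x$ with a lift $Z$ of norm $1$, put $\sigma(x)=\log\|F(Z)\|$. Telescoping gives
$$G(Z)=\sum_{n\ge0}d^{-n-1}\sigma(f^n(x)).$$
Two points at chordal distance less than $\epsilon$ have lifts $Z,Z'$ of norm $1$ with $\|Z-Z'\|<\epsilon$. Then $\|F(Z)-F(Z')\|<\epsilon$, so $\sigma$ takes the same value at both points. By equicontinuity, all $x$ near $a$ satisfy $\sigma(f^n(x))=\sigma(f^n(a))$ for every $n$. Hence $\chi(x)=\chi(a)$ for these $x$.

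From now on suppose, for a contradiction, that $\chi(a)\ne0$.

**Step 2: the backward orbit distinguishes the points of the forward orbit.** Put
$$a_n=f^n(\infty)\quad(n\ge1),\qquad W=\bigcup_{j\ge1}f^{-j}(\infty).$$
Since $\mathbb R/\mathbb Q$ is a $\mathbb Q$-vector space, the elements $d^n\chi(a)$, $n\in\mathbb Z$, are well defined and distinct. The function $\chi$ equals $\chi(a)$ near $\infty$, and equals $d^{-j}\chi(a)$ on $f^{-j}(\infty)$. It equals $d^n\chi(a)$ near $a_n$, because nonconstant rational maps are open. It follows that $W\subset\mathbb L$, that $(a_n)$ is a bounded sequence in $\mathbb L$, and that
$$R_n:=\operatorname{dist}(a_n,W)\in(0,\infty).$$

We claim:
$$\text{if }m\ne n,\text{ then }|a_m-w|\ne|a_n-w|\text{ for some }w\in W.\tag{12}$$
Let $Q_j(z)$ be the second coordinate of $F^j(z,1)$. It is a polynomial whose roots lie in $W$. We have $F^j(a_n,1)=Q_j(a_n)\cdot(a_{n+j},1)$, and the orbit is bounded, so
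$$G(a_n,1)=\lim_{j\to\infty}d^{-j}\log|Q_j(a_n)|.$$
If (12) failed, factoring $Q_j$ would give $|Q_j(a_m)|=|Q_j(a_n)|$ for all $j$. Then $\chi(a_m)=\chi(a_n)$, which is false. This proves (12).

Let $S\subset\mathbb L$ be the set of poles of $f$ and zeros of $f'$. It is finite, and it is nonempty because $f(\infty)\neq\infty$. Fix a finite extension $L$ of $k_\gamma$ containing $S$. Put $B_n=\overline\Delta(a_n,R_n)$.

**Step 3: $B_n$ misses $S$ for all large $n$.** Suppose first that a pole $y$ of $f$ lies in infinitely many $B_n$. Since $y\in W$, for these $n$ we have $R_n=|a_n-y|\in|L^*|$. These numbers are bounded above. They are also bounded away from $0$, because $f(a_n)$ is bounded. By discreteness, two such indices $m\ne n$ have $R_m=R_n$. Then, for every $w\in W$,
$$|a_m-a_n|\le R_m=R_n\le\min(|a_m-w|,|a_n-w|).$$
The ultrametric inequality gives $|a_m-w|=|a_n-w|$, contradicting (12).

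So $B_n$ contains no pole of $f$ for large $n$. For such $n$, the disc $f(\Delta(a_n,R_n))=\Delta(a_{n+1},R_n')$ given by Lemma 4 misses $W$, because $f^{-1}(W)\subset W$. Hence
$$R_n'\le R_{n+1},\tag{13}$$
and Lemma 4(b) gives $f(B_n)\subset B_{n+1}$. Thus, for large $n$, no iterate of $f$ has a pole in $B_n$. In other words, $B_n\cap W=\emptyset$.

These discs are pairwise disjoint. Indeed, if two of them met, one would contain both centres. Since that disc misses $W$, the two centres would be equidistant from each point of $W$, contradicting (12). As $S$ is finite, there is therefore an index $m$ such that $B_n\cap S=\emptyset$ for all $n\ge m$.

**Step 4: enlarging a disc.** For $n\ge m$, put $\rho_n=|(f^{n-m})'(a_m)|\in|L^*|$. Lemma 4(c) and (13) give $|f'(a_n)|R_n\le R_{n+1}$. By the chain rule,
$$\rho_nR_m\le R_n<\operatorname{dist}(a_n,S).$$
The numbers $\operatorname{dist}(a_n,S)/\rho_n$, for $n\ge m$, thus exceed $R_m>0$. They lie in the discrete group $|L^*|$, so they have a minimum $r>R_m$.

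By the choice of $r$, every disc $\Delta(a_n,\rho_nr)$ with $n\ge m$ misses $S$. Lemma 4 and induction give
$$f^{n-m}(\Delta(a_m,r))=\Delta(a_n,\rho_nr)\subset\mathbb L\qquad(n\ge m).$$
So $\Delta(a_m,r)$ misses $W$. This contradicts $r>R_m=\operatorname{dist}(a_m,W)$.

Hence $\chi(a)=0$, that is, $\eta_\gamma\in\mathbb Q$. ∎

If $a$ is totally Fatou, Theorem B shows that $D$ is a $\mathbb Q$-divisor. Its degree is $\hat h_f(a)$ by §3.1, and Theorem A gives (1). This proves the DeMarco–Mavraki theorem.
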